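\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=2.8cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{assumption}{Assumption}
\numberwithin{equation}{section}

\newcommand{\e}{\varepsilon}
\newcommand{\w}{\omega}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\ah}{a_{\rm hom}}
\newcommand{\dhom}{\mathrm{d}_{\rm hom}}
\newcommand{\dx}{\,\mathrm{d}x}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Div}{div}

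\begin{document}

\title[Quantitative homogenization of degenerate monotone systems]{Quantitative stochastic homogenization of degenerate monotone systems under almost minimal moment conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study stochastic homogenization of elliptic systems $-\Div a(\w,\frac x\e,\nabla u)=f$, where $a$ is monotone, need not be a gradient, and has $p$-growth with respect to a degenerate matrix weight $A$. For ergodic media we prove homogenization as soon as $|A|^p$ and $|A^{-1}|^{p/(p-1)}$ are integrable. Our main result is an algebraic rate of convergence when the medium has a finite range of dependence and these quantities have a moment of some order $1+\delta>1$. It holds in every dimension $d\geq2$, for every $p\in(1,+\infty)$, and without strict monotonicity. For $p\neq d$ the exponent does not depend on the size of the moments, so that homogenization sets in at a length which is polynomial in the contrast. A periodic example shows that the estimate fails for $\delta=0$.
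\end{abstract}

\maketitle
{\small
\noindent\textbf{Keywords:} Stochastic homogenization, monotone operators, degenerate $p$-growth, convergence rates, high contrast

\noindent\textbf{MSC 2020:} 35B27, 35J70, 47H05, 60E15
}

\section{Introduction}
The stochastic homogenization of nonlinear variational problems goes back to Dal Maso and Modica \cite{DMM}, who identified the almost sure $\Gamma$-limit of
\begin{equation*}
u\mapsto\int_D W(\w,\tfrac x\e,\nabla u(x))\dx
\end{equation*}
for stationary, ergodic, convex integrands with standard $p$-growth. Media with arbitrarily stiff or soft regions do not have standard growth. Following the discrete analysis in \cite{NSS}, M.~Ruf and T.~Ruf \cite{RR} replaced it by
\begin{equation}\label{eq:Wgrowth}
c|\xi A(\w,x)|^p\leq W(\w,x,\xi)\leq|\xi A(\w,x)|^p+\Lambda(\w,x)
\end{equation}
with a diagonal matrix $A$. They proved $\Gamma$-convergence and, for strictly convex and differentiable $W$, convergence of the Euler-Lagrange equations, assuming only that
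\begin{equation}\label{eq:w}
w:=|A|^p+|A^{-1}|^{p/(p-1)}+\Lambda
\end{equation}
has finite expectation. They also showed that the exponents in \eqref{eq:w} cannot be lowered for ergodic media. More general growth conditions were treated later in \cite{RS,APS}.

This leaves two questions. The first one is raised in \cite{RR}: what happens for degenerate equations that are not variational? The $G$-convergence of monotone operators is classical under standard growth \cite{CDD}, but the nonlinear degenerate results that we know require Muckenhoupt weights \cite{DS,EPPW}. The second question is how fast the limit is attained when the medium is mixing.

Convergence rates are well understood for uniformly elliptic equations. We refer to \cite{Yu,GO} for linear equations, to \cite{AS} for uniformly convex functionals with quadratic growth, and to \cite{AM,FN} for uniformly monotone operators. For $p>2$, Clozeau and Gloria \cite{CG} treat operators that are non-degenerate at the origin, with smooth Gaussian coefficients and a restriction on $p$ when $d\geq4$; see also \cite{KS}. With degenerate weights, the quantitative theory has so far been a linear one. It covers percolation clusters \cite{AD}, moment conditions combined with a spectral gap inequality \cite{AN,BK,GQ}, and coefficients that are elliptic in a coarse-grained sense \cite{AK}. These works rest on elliptic regularity on large scales. Under moment conditions alone, such regularity requires integrability that grows with the dimension: if the largest eigenvalue is in $L^s$ and the inverse of the smallest one is in $L^t$, then the threshold for local boundedness is $\frac1s+\frac1t=\frac{2}{d-1}$, see \cite{BS,AAKT}. For $d\geq3$ this is far from the condition $s=t=1$ of the qualitative theory. To our knowledge no algebraic rate was known near $s=t=1$ for general media with a finite range of dependence, even for linear scalar equations.

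In this paper we answer both questions for the Dirichlet problem
\begin{equation}\label{eq:PDE}
-\Div a(\w,\tfrac x\e,\nabla u)=f\quad\text{in }D,\qquad u=g\quad\text{on }\partial D,
\end{equation}
where $u$ takes values in $\R^m$ and $a$ is continuous and monotone in its last variable, with growth modelled on \eqref{eq:Wgrowth}. Theorem \ref{thm.qual} gives homogenization for ergodic media under the condition $\E[w]<+\infty$. Our main result is Theorem \ref{thm.main}. If the range of dependence is finite and $\E[w^{1+\delta}]\leq\Theta$ for some $\delta>0$, then local averages of the gradient and of the flux obey the homogenized constitutive law up to an error $\e^{\alpha}$. We need no strict monotonicity, no modulus of continuity and no regularity in space. When the monotonicity is quantified, Theorem \ref{thm.rate} turns this into an algebraic rate for the solutions. Example \ref{ex.optimal} shows that Theorem \ref{thm.main} is false for $\delta=0$.

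For $p\neq d$ the exponent $\alpha$ does not depend on $\Theta$, and the estimate holds as soon as $1/\e$ exceeds a power of $\Theta$. For linear equations, Armstrong and Kuusi \cite{AK} bounded the homogenization length by $\exp(C\log^2(1+\Theta))$ and conjectured a power law. Our result gives a power law for nonlinear and non-variational problems, in particular for all uniformly monotone scalar equations with quadratic growth in dimensions $d\geq3$. The linear, uniformly elliptic case is under active investigation, and we claim no priority for it.

Let us describe the proof. The method of oscillating test functions of Murat, Tartar and Minty compares a solution with a corrector in the same medium. To make it quantitative one has to show that the corrector is almost flat, and this is where regularity usually enters. We instead use the corrector of a \emph{different} medium. The only property of the corrector that matters for the comparison is the value of one random variable $Z$, whose expectation is explicit. The event that $Z$ is not much larger than its expectation has a probability which is at least polynomially small. By Talagrand's convex distance inequality \cite{Ta}, a typical medium can be moved into this event by changing it only on a set that carries little energy of the given solution. For this to work, the energy of the solution must not concentrate on a single small cube, which we prove directly. Monotonicity is then applied where the two media agree.

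Several ingredients have precedents. Concentration and a count of coarse profiles were combined by Alexander \cite{Al} in first passage percolation. Bounds on the influence of a single cell in dimensions $d\geq3$ go back to Yurinskii \cite{Yu}. Truncation as a substitute for weighted Poincar\'e inequalities is used in \cite{ZP,RR}, and for $p=d$ we use Widman's hole-filling argument.

Section \ref{s.prelim} fixes the framework and Section \ref{s.results} contains the statements. All proofs are given in Section \ref{s.proofs}.

\section{Preliminaries and notation}\label{s.prelim}
\subsection{General notation}
We fix $d\geq2$, $m\geq1$ and $p\in(1,+\infty)$, and set $p'=p/(p-1)$. The space $\R^{m\times d}$ carries the Euclidean product $\xi\cdot\sigma$ and its norm, and $J(\xi)=|\xi|^{p-2}\xi$. For the weights $A$ we use the operator norm. We write $U=(0,1)^d$ and $D_\eta=\{x\in D:\dist(x,\partial D)>\eta\}$, and $S^\ell$ is the $\ell$-neighborhood of a set $S$. We fix a radial mollifier $0\leq\rho\in C_c^\infty(B_1)$ and put $[h]_s=h*\rho_s$ and $[h]_{\ell,r}=[[h]_\ell]_r$. Target spaces are omitted from the notation of function spaces.

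For $M\geq1$ let $P_M(z)=Mz/\max\{M,|z|\}$, $z\in\R^m$. If $u\in W^{1,1}$, then $\nabla P_M(u)=\nabla u$ a.e.\ on $\{|u|\leq M\}$. Moreover $|\nabla P_M(u)A|\leq|\nabla uA|$ for every matrix $A$, because the derivative of $P_M$ acts from the left.

\subsection{Stationarity, ergodicity and concentration}
Let $(\Omega,\F,\P)$ be a complete probability space with a jointly measurable, measure-preserving and ergodic group action $\{\tau_x\}_{x\in\R^d}$. We identify a random variable $h$ with the field $h(\w,x)=h(\tau_x\w)$. Let $F_{\rm pot}$ be the space of all $h\in L^1(\Omega,\R^{m\times d})$ with $\E[h]=0$ whose realizations have curl-free rows. We take the following facts from \cite{RR}.
\begin{itemize}
\item[(F1)] If $h\in L^1(\Omega)$, then almost surely $h(\w,\cdot/\e)\rightharpoonup\E[h]$ in $L^1$ on bounded sets (Lemma 4.1).
\item[(F2)] $F_{\rm pot}$ is closed in $L^1(\Omega)$, and almost all realizations of its elements are gradients of $W^{1,1}_{\rm loc}$-functions (Lemma 4.11). If $Q$ is a cube and $v:\Omega\to W_0^{1,1}(Q)$ is measurable with $\E\|\nabla v\|_{L^1}<+\infty$, then $\w\mapsto\int_Q\nabla v(\tau_{-y}\w)(y)\,\mathrm dy$ belongs to $F_{\rm pot}$ (proof of Lemma 4.13).
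\item[(F3)] On a bounded Lipschitz set, weak convergence in $W^{1,1}$ implies strong convergence in $L^{d/(d-1)}$ (Theorem B.1).
\item[(F4)] Consider an integral functional on $W_0^{1,1}(Q)$ whose integrand is nonnegative, jointly measurable and continuous in the gradient. If it has a minimizer with finite energy almost surely, then a minimizer can be chosen measurably in $\w$ (Appendix C).
\end{itemize}
We use Talagrand's inequality \cite[Theorem 4.1.1]{Ta} in the following form.

\begin{theorem}\label{thm.Talagrand}
Let $\mathbf P$ be a product probability measure on a product of $n$ Polish spaces, let $\mathcal K$ be a compact set with $\mathbf P(\mathcal K)>0$, and let $T>0$. Outside a Borel set of measure at most $e^{-T^2/4}/\mathbf P(\mathcal K)$, every point $x$ has the following property: for each $\mathsf c\in[0,+\infty)^n$ there is $x'\in\mathcal K$ with
\begin{equation*}
\sum_{j:\,x_j\neq x_j'}\mathsf c_j\leq T\Big(\sum_j\mathsf c_j^2\Big)^{1/2}.
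\end{equation*}
\end{theorem}

\subsection{Framework and assumptions}
\begin{assumption}\label{a.1}
The maps $a:\Omega\times\R^{m\times d}\to\R^{m\times d}$, $A:\Omega\to\R^{d\times d}$ and $\Lambda:\Omega\to[0,+\infty)$ are measurable, $A$ is symmetric and positive definite, and
\begin{itemize}
\item[(A1)] $a(\w,\cdot)$ is continuous and $(a(\w,\xi)-a(\w,\xi'))\cdot(\xi-\xi')\geq0$ for all $\xi,\xi'$;
\item[(A2)] for some $c\in(0,1]$ and all $\w,\xi$,
\begin{equation*}
a(\w,\xi)\cdot\xi\geq c\big(|\xi A(\w)|^p+|a(\w,\xi)A(\w)^{-1}|^{p'}\big)-\Lambda(\w);
\end{equation*}
\item[(A3)] the function $w$ in \eqref{eq:w} belongs to $L^1(\Omega)$.
\end{itemize}
\end{assumption}
Condition (A2) expresses both coercivity and the growth bound $|a(\xi)A^{-1}|^{p'}\leq C(|\xi A|^p+\Lambda)$. It holds for $a(\w,\xi)=a_0(\w,\xi A)A$ whenever $a_0$ has standard $p$-growth and coercivity. Given a field $e$ and its flux $\sigma=a(e)$, we call
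\begin{equation*}
\En=|eA|^p+|\sigma A^{-1}|^{p'}
\end{equation*}
the energy density. We constantly use that $w\geq1$, that $|\sigma\cdot e|\leq|\sigma A^{-1}||eA|\leq\En$, and that
\begin{equation}\label{eq:unweighted}
|e|\leq|eA|\,w^{1/p'},\qquad|\sigma|\leq|\sigma A^{-1}|\,w^{1/p}.
\end{equation}

For an open set $V$, let $\F(V)$ be generated by the countably many variables $\int_{Q}\arctan Y(\w,x)\dx$. Here $Q\subset V$ is a rational box, and $Y$ is $\Lambda$, an entry of $A$, or an entry of $a(\cdot,\xi)$ with $\xi$ rational. These variables determine the coefficients a.e.\ in $V$.

\begin{assumption}\label{a.2}
Assumption \ref{a.1} holds, $\Omega$ is the completion of a standard Borel space, and
\begin{itemize}
\item[(B1)] $\E[w^{1+\delta}]\leq\Theta$ for some $\delta\in(0,1]$ and $\Theta\geq1/c$;
\item[(B2)] $\F(V)$ and $\F(V')$ are independent whenever $\dist(V,V')\geq1$.
\end{itemize}
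\end{assumption}

In physical space all coefficients are evaluated at $(\w,x/\e)$, which we mostly suppress. For a bounded open set $D$ let
\begin{equation*}
X_0(D)=\{v\in W_0^{1,1}(D):\ \nabla vA\in L^p(D)\}.
\end{equation*}
For $g\in W^{1,\infty}(\R^d)$ and $f\in L^d(D)$, a \emph{solution} of \eqref{eq:PDE} is a function $u\in g+X_0(D)$ whose flux $\sigma=a(\nabla u)$ satisfies $\int_D\sigma\cdot\nabla v=\int_Df\cdot v$ for all $v\in X_0(D)$. This is the notion used in \cite{RR}. If $w\in L^1(D)$, then $X_0(D)$ is reflexive for the norm $\|\nabla vA\|_{L^p}$, and solutions exist by the Browder-Minty theorem.

Finally, let $\mathcal P=\{h\in F_{\rm pot}:hA\in L^p(\Omega)\}$. A \emph{corrector} for $(\xi,q)$ is a field $e\in\xi+\mathcal P$ whose flux $\sigma=a(e)$ satisfies
\begin{equation*}
\E[\sigma\cdot h]=0\quad\text{for all }h\in\mathcal P,\qquad\E[\sigma]=q.
\end{equation*}
The homogenized operator $\ah$ is the set of all pairs $(\xi,q)$ that admit a corrector. We also write $q\in\ah(\xi)$, and we measure the distance to this graph by
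\begin{equation*}
\dhom(\xi_0,q_0)=\inf\{|\xi-\xi_0|^p+|q-q_0|^{p'}:\ (\xi,q)\in\ah\}.
\end{equation*}

\section{Main results}\label{s.results}
We begin with the qualitative statement.

\begin{theorem}\label{thm.qual}
Under Assumption \ref{a.1}, the graph $\ah$ is maximal monotone, $\ah(\xi)\neq\emptyset$ for all $\xi$, and
\begin{equation}\label{eq:homgrowth}
q\cdot\xi\geq c\,\E[w]^{1-\max\{p,p'\}}\big(|\xi|^p+|q|^{p'}\big)-\E[\Lambda]\qquad\text{for all }(\xi,q)\in\ah.
\end{equation}
Almost surely the following holds. Let $D$ be a bounded, open Lipschitz set, $g\in W^{1,\infty}(\R^d)$ and $f_\e\rightharpoonup f$ in $L^d(D)$. Let $u_\e$ solve \eqref{eq:PDE} with right-hand side $f_\e$ and flux $\sigma_\e$. Then, up to subsequences, $u_\e\rightharpoonup u$ in $W^{1,1}(D)$ and $\sigma_\e\rightharpoonup\sigma$ in $L^1(D)$, where
\begin{equation}\label{eq:homPDE}
u\in g+W_0^{1,p}(D),\qquad\sigma\in L^{p'}(D),\qquad-\Div\sigma=f,\qquad\sigma\in\ah(\nabla u)\ \text{ a.e.}
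\end{equation}
If $a(\w,\cdot)$ is strictly monotone, then $\ah$ is a continuous, strictly monotone function and the whole family converges.
\end{theorem}

\begin{remark}
If $W$ is convex and differentiable and satisfies \eqref{eq:Wgrowth}, then $a=\partial_\xi W$ satisfies (A2), because $a(\xi)\cdot\xi=W(\xi)+W^*(a(\xi))$. By \cite[Lemma 4.13]{RR} and maximality, $\ah$ is then the subdifferential of the homogenized integrand. Thus all results of this section apply to the Euler-Lagrange equations studied in \cite{RR}, under the respective assumptions.
\end{remark}

We say that $(D,f,g)$ are \emph{data of size $1/\eta$} if $D\subset U$ is open and $\|f\|_{L^\infty(D)}+\|g\|_{W^{1,\infty}(\R^d)}\leq1/\eta$. The following is our main result.

\begin{theorem}\label{thm.main}
Under Assumption \ref{a.2} there are exponents $\gamma_2\geq\gamma_1\geq2$, depending only on
\begin{equation}\label{eq:dependence}
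d,\ m,\ p,\ \delta,\qquad\text{on }c\text{ if }m\geq2,\qquad\text{and on }\Theta\text{ if }p=d,
\end{equation}
with the following property. Let $0<\eta\leq1/(2\Theta)$, $\lambda=\eta^{\gamma_1}$ and $0<\e\leq\eta^{\gamma_2}$. With probability at least $1-\eta$, every solution $u_\e$ of \eqref{eq:PDE} with any data of size $1/\eta$ and its flux $\sigma_\e$ satisfy
\begin{equation}\label{eq:main}
\int_{D_\eta}\dhom\big([\nabla u_\e]_\lambda,[\sigma_\e]_\lambda\big)\dx\leq\eta.
\end{equation}
\end{theorem}

\begin{remark}\label{r.main}
a) The choice $\eta=\e^{1/\gamma_2}$ gives an algebraic rate as soon as $1/\e\geq(2\Theta)^{\gamma_2}$. For $p\neq d$ this length is polynomial in $\Theta$. The exponent $1/\gamma_2$ produced by the proof is small, and we do not determine the optimal one.

b) For a linear scalar equation with symmetric coefficients $\mathbf a$, take $A=\mathbf a^{1/2}$. Then (B1) asks for $|\mathbf a|,|\mathbf a^{-1}|\in L^{1+\delta}(\Omega)$, in every dimension. A monotone scalar operator with $a(\xi)\cdot\xi\geq|\xi|^2$ and $|a(\xi)|\leq\Theta_0|\xi|$ is covered by $A=I$ and $\Theta=4(1+\Theta_0^2)$.

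c) Theorems \ref{thm.main} and \ref{thm.rate} also hold for media that are stationary only under $\Z^d$, such as periodic media and random checkerboards. In that case (B1) reads $\E\int_Uw^{1+\delta}\leq\Theta$; see Remark \ref{r.Zd}. In this class Theorem \ref{thm.main} fails for $\delta=0$ and $d\geq3$ (Example \ref{ex.optimal}).
\end{remark}

Without strict monotonicity, solutions need not be unique, and \eqref{eq:main} is the natural form of an error estimate. To compare the solutions themselves, we assume that for some $p_1\geq p$ and $c_1>0$ and all $\xi\neq\xi'$
\begin{equation}\label{eq:strong}
(a(\xi)-a(\xi'))\cdot(\xi-\xi')\geq c_1\big(\Lambda^{1/p}+|\xi A|+|\xi'A|\big)^{p-p_1}|(\xi-\xi')A|^{p_1}.
\end{equation}
The weighted $p$-Laplacian $a(\xi)=J(\xi A)A$ satisfies this with $p_1=\max\{p,2\}$.

\begin{theorem}\label{thm.rate}
Let Assumption \ref{a.2} and \eqref{eq:strong} hold. Let $D\subset U$ be an open Lipschitz set, $f\in L^\infty(D)$ and $g\in W^{1,\infty}(\R^d)$, and let $\bar u$ solve \eqref{eq:homPDE}. There are constants $\alpha,C>0$, depending on these data and on the constants in the assumptions, and a random variable $\mathcal X$ with $\P(\mathcal X>t)\leq Ct^{-\alpha}$ for all $t>0$, such that
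\begin{equation*}
\|u_\e-\bar u\|_{L^{d/(d-1)}(D)}\leq C\e^\alpha\qquad\text{whenever }1/\e>\mathcal X.
\end{equation*}
\end{theorem}

\section{Proofs}\label{s.proofs}
\subsection{Correctors and the homogenized operator}
\begin{lemma}\label{l.corrector}
Let Assumption \ref{a.1} hold.
\begin{itemize}
\item[(a)] The graph $\ah$ has the properties stated in Theorem \ref{thm.qual}. A corrector for $(\xi,q)$ satisfies $\E[\sigma\cdot e]=q\cdot\xi$ and $\E[\En]\leq Cc^{-p}(1+|\xi|^p)\E[w]$.
\item[(b)] Let $q_*\in\ah(0)$. For every $(\xi_0,q_0)$ there is $(\xi,q)\in\ah$ with
\begin{equation}\label{eq:Minty}
\dhom(\xi_0,q_0)\leq-2(q_0-q)\cdot(\xi_0-\xi),\qquad|\xi|\leq C\big(|\xi_0|+|q_0-q_*|^{1/(p-1)}\big).
\end{equation}
\item[(c)] If $\sigma$ is the flux of a corrector, then almost surely $\int\sigma(\w,x)\cdot\nabla v\dx=0$ for all compactly supported $v\in W^{1,1}(\R^d)$ with $\nabla vA(\w,\cdot)\in L^p(\R^d)$.
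\end{itemize}
\end{lemma}
\begin{proof}
By \eqref{eq:unweighted} and (F2), the space $\mathcal P$ is complete for the norm $\|hA\|_{L^p(\Omega)}$, and hence reflexive. The Browder-Minty theorem gives a corrector for every $\xi$. Testing with $e-\xi$ yields $\E[\sigma\cdot e]=\E[\sigma\cdot\xi]=q\cdot\xi$. The energy bound then follows from (A2) and Young's inequality, and \eqref{eq:homgrowth} from (A2), \eqref{eq:unweighted} and H\"older's inequality. For two correctors we have in the same way
\begin{equation}\label{eq:hommono}
(q-q')\cdot(\xi-\xi')=\E[(\sigma-\sigma')\cdot(e-e')]\geq0.
\end{equation}

Next we apply the Browder-Minty theorem on $\R^{m\times d}\oplus\mathcal P$ to find $e$ in this space with
\begin{equation*}
\E[a(e)\cdot h]+J(\E[e]-\xi_0)\cdot\E[h]=q_0\cdot\E[h]\qquad\text{for all }h\in\R^{m\times d}\oplus\mathcal P.
\end{equation*}
Then $e$ is a corrector for a pair $(\xi,q)$ with $q_0-q=J(\xi-\xi_0)$. Therefore
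\begin{equation*}
-(q_0-q)\cdot(\xi_0-\xi)=|\xi-\xi_0|^p=|q-q_0|^{p'},
\end{equation*}
which proves maximality and the first inequality in \eqref{eq:Minty}. From $(q-q_*)\cdot\xi\geq0$ we obtain $|\xi-\xi_0|^p\leq|q_0-q_*||\xi|+|\xi-\xi_0|^{p-1}|\xi_0|$, which gives the second one. If $a$ is strictly monotone, equality in \eqref{eq:hommono} forces $e=e'$. So $\ah$ is single-valued and strictly monotone. It is continuous because it is locally bounded and has a closed graph.

For (c), fix a cube $Q$ and let $v(\w)\in W_0^{1,1}(Q)$ be the unique minimizer of
\begin{equation*}
\int_Q\tfrac1p|\nabla vA|^p-\sigma\cdot\nabla v+\tfrac1{p'}|\sigma A^{-1}|^{p'}\dx.
\end{equation*}
It is measurable by (F4), and $\int_Q\sigma\cdot\nabla v=\int_Q|\nabla vA|^p\leq\int_Q|\sigma A^{-1}|^{p'}$. By (F2) and Jensen's inequality, $h(\w)=\int_Q\nabla v(\tau_{-y}\w)(y)\,\mathrm dy$ belongs to $\mathcal P$. Stationarity gives $0=\E[\sigma\cdot h]=\E\int_Q\sigma\cdot\nabla v$, so that $v=0$ almost surely. The Euler-Lagrange equation at $v=0$ is the claim on $Q$, and countably many cubes suffice.
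\end{proof}

\subsection{Proof of qualitative homogenization}
\begin{proof}[Proof of Theorem \ref{thm.qual}]
Choose a countable dense subset of $\ah$ and a corrector for each of its points. We fix $\w$ such that Lemma \ref{l.corrector} (c) holds for these correctors, and (F1) holds for $w$, $\Lambda$ and their fields $e$, $\sigma$, $\sigma\cdot e$ and $\En$.

Testing with $u_\e-g$ and using (A2), \eqref{eq:unweighted} and the Sobolev inequality, we see that the energy of $u_\e$ is bounded. By \eqref{eq:unweighted} and (F1), the fields $\nabla u_\e$ and $\sigma_\e$ are equi-integrable, so they converge weakly in $L^1$ along a subsequence. For bounded $\Phi$ we have
\begin{equation*}
\Big|\int_D\nabla u\cdot\Phi\Big|\leq C\lim_{\e\to0}\Big(\int_Dw|\Phi|^{p'}\Big)^{1/p'}\leq C\|\Phi\|_{L^{p'}}.
\end{equation*}
Hence $\nabla u\in L^p$, and likewise $\sigma\in L^{p'}$. It remains to prove the last property in \eqref{eq:homPDE}. By (F3),
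\begin{equation*}
\int_D\sigma_\e\cdot\nabla u_\e=\int_D\sigma_\e\cdot\nabla g+f_\e\cdot(u_\e-g)\longrightarrow\int_D\sigma\cdot\nabla g+f\cdot(u-g)=\int_D\sigma\cdot\nabla u.
\end{equation*}
Along a further subsequence the nonnegative measures $(\sigma_\e\cdot\nabla u_\e+\Lambda)\dx$ converge weakly$^*$ in $D$ to a measure $\mu$. Write the density of its absolutely continuous part as $\sigma\cdot\nabla u+\E[\Lambda]+\Delta$. Then $\int_D\Delta\leq0$.

Take one of the chosen correctors, for $(\xi,q)$ say. Denote its rescaled realization by $\nabla u'_\e$, normalized so that $u_\e'\to\xi x$ in $L^1(D)$, and its flux and energy density by $\sigma'_\e$ and $\En'_\e$. Let $0\leq\varphi\in C_c^\infty(D)$. Since $\En'_\e$ is equi-integrable, the error made by replacing $u_\e$ with $P_M(u_\e)$ in $\int\varphi\,\sigma'_\e\cdot\nabla u_\e$ vanishes as $M\to+\infty$, uniformly in $\e$. By Lemma \ref{l.corrector} (c),
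\begin{equation*}
\int\varphi\,\sigma'_\e\cdot\nabla P_M(u_\e)=-\int\sigma'_\e\cdot(P_M(u_\e)\otimes\nabla\varphi)\longrightarrow\int\varphi\,q\cdot\nabla P_M(u).
\end{equation*}
Thus $\int\varphi\,\sigma_\e'\cdot\nabla u_\e\to\int\varphi\,q\cdot\nabla u$. For $M>\sup_D|\xi x|$, the integral of $\En'_\e$ over $\{|u'_\e|>M\}$ tends to zero. Testing \eqref{eq:PDE} with $\varphi P_M(u'_\e)$ therefore shows that $\int\varphi\,\sigma_\e\cdot\nabla u'_\e\to\int\varphi\,\sigma\cdot\xi$.

We can now pass to the limit in $\int\varphi(\sigma_\e-\sigma'_\e)\cdot(\nabla u_\e-\nabla u'_\e)\geq0$ and find
\begin{equation*}
(\sigma-q)\cdot(\nabla u-\xi)\geq-\Delta\qquad\text{a.e.\ in }D.
\end{equation*}
By density this holds for all $(\xi,q)\in\ah$ outside a common null set. Then \eqref{eq:Minty} gives $\dhom(\nabla u,\sigma)\leq2\Delta$. As $\int_D\Delta\leq0$ and $\ah$ is closed, \eqref{eq:homPDE} follows. In the strictly monotone case its solution is unique.
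\end{proof}

\subsection{Regular media}
From now on Assumption \ref{a.2} holds and $0<\eta\leq1/(2\Theta)$. The letters $C\geq1$ and $\beta\in(0,1]$ denote constants that depend only on the parameters in \eqref{eq:dependence} and may change from line to line. We write
\begin{equation*}
X\lesssim Y\qquad\text{if}\qquad X\leq\eta^{-C}Y.
\end{equation*}
This notation absorbs constants and fixed powers of $\Theta$, $1/c$ and $1/\eta$. All other parameters will be displayed.

Set $\nu=1+\delta/3$, so that $\nu^2\leq1+\delta$. Given $\e$, we call $\w$ \emph{$\ell$-regular} if
\begin{equation*}
\fint_{B_s(x)}w(\w,\tfrac y\e)^\nu\,\mathrm dy\leq C_d\Theta\qquad\text{for all }x\in[-1,2]^d\text{ and }s\in[\ell,d],
\end{equation*}
where $C_d$ is a sufficiently large dimensional constant.

\begin{lemma}\label{l.regular}
For $\e\leq\ell\leq1$, the probability that $\w$ is not $\ell$-regular is at most $C\ell^{-d}(\e/\ell)^{d(\nu-1)}$.
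\end{lemma}
\begin{proof}
The variables $Y_z=\int_{z+U}w(\w,x)^\nu\dx$, $z\in\Z^d$, satisfy $\E[Y_z],\E[Y_z^\nu]\leq\Theta$. They are independent within each class modulo $2\Z^d$. Let $n=\lceil\ell/\e\rceil$. By the von Bahr-Esseen inequality \cite{BE}, the sum over a cube of side $n$ satisfies $\E|\sum(Y_z-\E[Y_z])|^\nu\leq Cn^d\Theta$. So the average over this cube exceeds $2\Theta$ with probability at most $Cn^{-d(\nu-1)}$. A union bound over $C\ell^{-d}$ cubes and a covering argument conclude the proof.
\end{proof}

\begin{lemma}\label{l.weights}
Let $\w,\w'$ be $\ell$-regular, with $\ell\leq\frac14$. Let $w$ be the weight of $\w$, let $A'$ be the matrix of $\w'$, and let $S\subset[-\frac12,\frac32]^d$ be measurable.
\begin{itemize}
\item[(i)] $\int_Sw\lesssim|S|^\beta$.
\item[(ii)] For $|z|\leq\frac14$ and every matrix field $h$,
\begin{equation*}
\int_Sw(x)[|h|]_\ell^p(x-z)\dx\leq C\Theta^C\int_{S^{\ell+|z|}}|hA'|^p,\qquad\int_S[|h|]_\ell^{p'}\leq C\Theta^C\int_{S^\ell}|h(A')^{-1}|^{p'}.
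\end{equation*}
\item[(iii)] If $M\geq1$, $|v|\leq M$ and $\|\nabla v\|_{L^1(S^{2\ell})}\lesssim1$, then
\begin{equation*}
\|w^{1/p}(v-[v]_\ell)\|_{L^p(S)}+\|w^{1/p}(v-[v]_{\ell,\ell})\|_{L^p(S)}\lesssim M\ell^\beta.
\end{equation*}
\end{itemize}
\end{lemma}
\begin{proof}
Part (i) is H\"older's inequality. By \eqref{eq:unweighted} and the regularity of $\w'$ we have $[|h|]_\ell^p(x)\leq C\Theta^C\fint_{B_\ell(x)}|hA'|^p$. Fubini's theorem and the regularity of $\w$ give the first bound in (ii), and the second one is analogous. For (iii), let $\nu'$ be conjugate to $\nu$ and let $\tilde v$ be either mollification. Then $\|v-\tilde v\|_{L^1(S)}\lesssim\ell$, and so
\begin{equation*}
\int_Sw|v-\tilde v|^p\leq\|w\|_{L^\nu(S)}\Big((2M)^{p\nu'-1}\|v-\tilde v\|_{L^1(S)}\Big)^{1/\nu'}\lesssim M^p\ell^{1/\nu'}.\qedhere
\end{equation*}
\end{proof}

\subsection{The energy of a solution does not concentrate}
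In this subsection $\w$ is $\ell$-regular, and $u$ is a solution with data of size $1/\eta$, flux $\sigma$ and energy density $\En$. Set $\theta_0=\frac14$ if $m=1$ and $\theta_0=\frac c4$ if $m\geq2$, and let $\theta=\min\{\theta_0,1/\nu',1/d\}$. We call a positive Lipschitz function $\kappa$ on $[0,+\infty)$ \emph{slowly varying} if $|t\kappa'(t)|\leq\theta_0\kappa(t)$. For $z\in W^{1,1}$ we then have
\begin{equation*}
\nabla\big(z\kappa(|z|)\big)=\kappa(|z|)\,(I+\vartheta\,n\otimes n)\nabla z\qquad\text{with }|n|\leq1,\ |\vartheta|\leq\theta_0.
\end{equation*}
For such $n$ and $\vartheta$, condition (A2) implies
\begin{equation}\label{eq:pointwise}
\sigma\cdot(I+\vartheta\,n\otimes n)\nabla u\geq\tfrac{3c}4\En-2\Lambda.
\end{equation}
Indeed, for $m=1$ the matrix is a scalar in $[\frac34,\frac54]$, and for $m\geq2$ the perturbation costs at most $\frac c4\En$.

\begin{lemma}\label{l.levels}
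We have $\int_D\En+\|u\|_{W^{1,1}(D)}\lesssim1$, and $\int_{\{|u|>M\}}\En\lesssim M^{-\theta}$ for all $M\geq1$.
\end{lemma}
\begin{proof}
Let $z=u-g$. Testing with $z$ and using (A2), \eqref{eq:unweighted} and the Sobolev inequality gives the first bound, together with $\|z\|_{L^{d/(d-1)}}\lesssim1$. Next we test with $z\kappa(|z|)$, where $\kappa(t)=(1+\min\{t,R\})^\theta$. By \eqref{eq:pointwise} and Young's inequality,
\begin{equation*}
\sigma\cdot\nabla\big(z\kappa(|z|)\big)\geq\kappa(|z|)\big(\tfrac c2\En-Cc^{1-p}(1+|\nabla g|^p)w\big).
\end{equation*}
Since $\theta\nu'\leq1$ and $1+\theta\leq d/(d-1)$, it follows that
\begin{equation*}
\int_D\kappa(|z|)\En\lesssim\int_Dw(1+|z|)^\theta+(1+|z|)^{1+\theta}\lesssim1.
\end{equation*}
Let $R\to+\infty$ and use $|g|\leq1/\eta$.
\end{proof}

We now derive a Caccioppoli inequality. Let $v=P_M(u)$, let $z\in\R^m$ with $|z|\leq M$, and let $\kappa$ be slowly varying. Let $\zeta\geq0$ be a bounded $W^{1,1}$-function with compact support in $D$ and $\nabla\zeta A\in L^p$. We write $\kappa$ for $\kappa(|v-z|)$ and test with $\zeta\kappa\,(v-z)\in X_0(D)$. On $\{|u|\leq M\}$ we use \eqref{eq:pointwise}, and on $\{|u|>M\}$ we use $|\sigma\cdot\nabla(\kappa(v-z))|\leq2\kappa\En$. This gives
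\begin{equation}\label{eq:Cacc}
\int\zeta\kappa\,\En\leq\frac Cc\Big(\int\zeta\kappa\,w+\int_{\{|u|>M\}}\zeta\kappa\,\En+\int\kappa|v-z|\big(|\sigma A^{-1}||\nabla\zeta A|+\zeta|f|\big)\Big).
\end{equation}

\begin{lemma}\label{l.nonconc}
There is $\gamma_0\geq2$, depending only on \eqref{eq:dependence}, such that $\int_{B_b(x_0)}\En\lesssim b^\beta$ whenever $B_\eta(x_0)\subset D$, $b\leq\eta^2/16$ and $\ell\leq b^{\gamma_0}$.
\end{lemma}
\begin{proof}
All balls are centered at $x_0$. We choose $\gamma_0$ so large that the factor $\ell^\beta$ in Lemma \ref{l.weights} (iii) is at most $b^3$.

\textbf{Case $p<d$.} We use \eqref{eq:Cacc} with $\kappa=1$, $z=0$ and a cut-off function between $B_b$ and $B_{2b}$. Since $\int_{B_{2b}}w\lesssim b^d$, we obtain
\begin{equation*}
\int_{B_b}\En\lesssim M^{-\theta}+Mb^{d/p-1}+Mb^d.
\end{equation*}
It suffices to take $M=b^{-(d/p-1)/2}$.

\textbf{Case $p=d$.} Let $E(s)=\int_{B_s}\En$, $s\in[b,\eta/4]$ and $M=s^{-1/2}$. Put $S=B_{3s}\setminus B_{2s}$ and $S'=B_{7s/2}\setminus B_{3s/2}$, and let $z$ be the mean of $[v]_\ell$ on $S'$. We use Jensen's inequality with $[w]_\ell\leq C\Theta$, then Poincar\'e's inequality, and then Lemma \ref{l.weights} (ii):
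\begin{equation*}
\|w^{1/p}([v]_{\ell,\ell}-z)\|_{L^p(S)}\leq C\Theta^C\|[v]_\ell-z\|_{L^p(S')}\leq C\Theta^Cs\,\big(E(4s)-E(s)\big)^{1/p}.
\end{equation*}
By Lemma \ref{l.weights} (iii), replacing $[v]_{\ell,\ell}$ by $v$ causes an error $\lesssim Mb^3\leq s^2$. Now \eqref{eq:Cacc}, with $\kappa=1$ and a cut-off function between $B_{2s}$ and $B_{3s}$, yields
\begin{equation*}
E(s)\leq C\Theta^C\big(E(4s)-E(s)\big)+\eta^{-C}s^{\theta/2}.
\end{equation*}
Hence $E(s)\leq\vartheta E(4s)+\eta^{-C}s^{\theta/2}$ with some $\vartheta<1$ that depends on $\Theta$ but not on $\eta$. Iteration gives the claim.

\textbf{Case $p>d$.} Let $\mu=1-d/p$, $M=b^{-1/2}$ and $z=[v]_\ell(x_0)$. By Lemma \ref{l.weights} (ii) and Morrey's inequality,
\begin{equation}\label{eq:Morrey}
|[v]_\ell(x)-z|\lesssim|x-x_0|^\mu\qquad\text{on }B_{\eta/2}.
\end{equation}
First take $\kappa(t)=(b^\mu+t)^{\theta/2}$ and a cut-off function between $B_b$ and $B_{2b}$. On $B_{2b}$ we have $\kappa\leq CM^{\theta/2}$ and $\kappa|v-z|\lesssim b^{\mu(1+\theta/2)}+M|v-[v]_\ell|$. So \eqref{eq:Cacc} and Lemma \ref{l.weights} (iii) give
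\begin{equation*}
\int_{B_b}|v-z|^{\theta/2}\En\lesssim M^2b^d+M^{-\theta/2}+b^{-1}\big(b^{d/p}b^{\mu(1+\theta/2)}+M^2b^3\big)\lesssim s,\qquad s:=b^{\mu\theta/4}.
\end{equation*}
Consequently the energy in $B_b\cap\{|v-z|>s\}$ is $\lesssim s^{1/2}$.

Next take $\kappa(t)=(1+t/s)^{-\theta}$ and a cut-off function between $B_R$ and $B_{2R}$, where $R=\eta s^{\theta/2}/4\geq b$. We have $\kappa\leq1$, $\kappa\geq\frac12$ on $[0,s]$, and $t\kappa(t)\leq s^\theta(1+t)$. Moreover $\|w^{1/p}(1+|v-z|)\|_{L^p(B_{2R})}\lesssim1$ by \eqref{eq:Morrey} and Lemma \ref{l.weights}. Thus \eqref{eq:Cacc} gives
\begin{equation*}
\int_{B_b\cap\{|v-z|\leq s\}}\En\lesssim R^d+M^{-\theta}+s^\theta/R\lesssim b^\beta.\qedhere
\end{equation*}
\end{proof}

\subsection{Comparison of solutions in two different media}
We call $\varphi$ \emph{admissible} if it is nonnegative, Lipschitz with constant $1/\eta$, and supported in $\overline{D_\eta}$. Given a solution $u$ with flux $\sigma$ and parameters $M\geq1$ and $\ell\leq r\leq\eta/4$, we define the coarse fields
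\begin{equation}\label{eq:GH}
G=\varphi\,[\nabla P_M(u)]_{\ell,r},\qquad H=[\varphi\sigma]_{\ell,r}.
\end{equation}
The next lemma says that monotonicity survives a change of the medium on a set that carries little energy of $u$. The second function in the comparison only needs to have bounded energy.

\begin{lemma}\label{l.comparison}
Let $\w_1,\w_2$ be $\ell$-regular. Let $u_1$ be a solution in the medium $\w_1$ with data of size $1/\eta$, let $\varphi$ be admissible, and define $G,H$ from $u_1$. Let $u_2\in W^{1,1}(U)$ have mean zero, and assume that in the medium $\w_2$ it satisfies $\int_U\En_2\lesssim1$ and $\int_U\sigma_2\cdot\nabla v=0$ for all $v\in X_0(U)$. Let $\chi:U\to[0,1]$ be Lipschitz with constant $L\geq1$, and assume that the coefficients of the two media agree a.e.\ on $\{\chi>0\}$. Set
\begin{equation*}
S=\{\chi<1\}\cap\supp\varphi,\qquad\mu_S=\int_{S^\ell}(\En_1+1).
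\end{equation*}
Then, for every $t\geq M$,
\begin{multline*}
-\int\varphi\,\sigma_1\cdot\nabla u_1-\int_U\big(\varphi\,\sigma_2\cdot\nabla u_2-H\cdot\nabla u_2-\sigma_2\cdot G\big)\\
\lesssim M^{-\beta}+r+\mu_S^\beta+(ML+r^{-d})t^{-\beta}+Lt\ell^\beta.
\end{multline*}
\end{lemma}
\begin{proof}
We index all coefficients by the medium. By (A1),
\begin{equation}\label{eq:mono}
\int\varphi\chi\,(\sigma_1-\sigma_2)\cdot(\nabla u_1-\nabla u_2)\geq0.
\end{equation}
In the two diagonal terms we may drop $\chi$ at the cost of an error $\lesssim\mu_S^\beta$, because (A2) gives
\begin{equation*}
\int\varphi\chi\,\sigma_i\cdot\nabla u_i\leq\int\varphi\,\sigma_i\cdot\nabla u_i+\int_S\varphi\,w_i.
\end{equation*}
It remains to treat the two mixed terms. Let $v_1=P_M(u_1)$ and $v_2=P_t(u_2)$.

\textbf{Step 1:} We replace $u_j$ by $v_j$. Lemma \ref{l.levels} gives
\begin{equation*}
\Big|\int\varphi\chi\,\sigma_2\cdot\nabla(u_1-v_1)\Big|\lesssim M^{-\beta}.
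\end{equation*}
No such decay is known for $u_2$. We show instead that $u_1$ has little energy where $u_2$ is large. Let $\vartheta$ vanish on $[0,\frac12]$, equal $1$ on $[1,+\infty)$, and be affine in between. Set $\zeta=\varphi\chi\,\vartheta(|u_2|/t)$. Since $A_1=A_2$ on $\{\chi>0\}$,
\begin{equation*}
|\nabla\zeta A_1|\lesssim L\,w_1^{1/p}\,\mathbf 1_{\{|u_2|>t/2\}}+t^{-1}|\nabla u_2A_2|.
\end{equation*}
By Poincar\'e's inequality, the set $\{|u_2|>t/2\}$ has measure $\lesssim1/t$. So \eqref{eq:Cacc} with $\kappa=1$ and $z=0$, together with Lemma \ref{l.weights} (i), yields
\begin{equation*}
\int_{\{|u_2|>t\}}\varphi\chi\,\En_1\lesssim M^{-\beta}+MLt^{-\beta}.
\end{equation*}
By H\"older's inequality, a bound of the same form holds for $|\int\varphi\chi\,\sigma_1\cdot\nabla(u_2-v_2)|$.

\textbf{Step 2:} We mollify and remove $\chi$. Let $\{i,j\}=\{1,2\}$. The function $\varphi\chi(v_j-[v_j]_\ell)$ has finite energy in the medium $\w_i$, because the media agree where it does not vanish. We use it to test the equation for $\sigma_i$. By Lemma \ref{l.weights} (iii),
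\begin{equation*}
\Big|\int\varphi\chi\,\sigma_i\cdot\nabla(v_j-[v_j]_\ell)\Big|\lesssim L\,\|w_i^{1/p}(v_j-[v_j]_\ell)\|_{L^p(\supp\varphi)}\lesssim Lt\ell^\beta.
\end{equation*}
Moreover, since one of the indices equals $1$, Lemma \ref{l.weights} (ii) gives
\begin{equation*}
\Big|\int\varphi(1-\chi)\,\sigma_i\cdot\nabla[v_j]_\ell\Big|\lesssim\Big(\int_S\En_i\Big)^{1/p'}\Big(\int_{S^\ell}\En_j\Big)^{1/p}\lesssim\mu_S^\beta.
\end{equation*}

\textbf{Step 3:} We pass to the scale $r$. We have
\begin{equation*}
\big|[v_j]_\ell-[v_j]_{\ell,r}\big|(x)\leq r\int\rho_r(z)\int_0^1[|\nabla v_j|]_\ell(x-sz)\,\mathrm ds\,\mathrm dz.
\end{equation*}
Minkowski's inequality and Lemma \ref{l.weights} (ii) show that $\|w_i^{1/p}([v_j]_\ell-[v_j]_{\ell,r})\|_{L^p(\supp\varphi)}\lesssim r$. Testing the equation for $\sigma_i$ with $\varphi([v_j]_\ell-[v_j]_{\ell,r})$, we get
\begin{equation*}
\Big|\int\varphi\,\sigma_i\cdot\nabla\big([v_j]_\ell-[v_j]_{\ell,r}\big)\Big|\lesssim r.
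\end{equation*}
The mixed terms in \eqref{eq:mono} have now been replaced by $\int\sigma_2\cdot G$ and $\int H\cdot\nabla v_2$. Finally, \eqref{eq:unweighted} and Lemma \ref{l.weights} (i) give
\begin{equation*}
\Big|\int H\cdot\nabla(u_2-v_2)\Big|\leq2\|H\|_{L^\infty}\int_{\{|u_2|>t\}}|\nabla u_2|\lesssim r^{-d}t^{-\beta}.\qedhere
\end{equation*}
\end{proof}

\subsection{Choice of the second medium}
The following proposition is the core of the paper.

\begin{proposition}\label{p.core}
There is $\gamma\geq1$, depending only on \eqref{eq:dependence}, such that for $\e\leq\eta^\gamma$ the following holds with probability at least $1-\eta$. The medium is $\eta$-regular, and
\begin{equation*}
\int\varphi\,(\sigma-q)\cdot(\nabla u-\xi)\dx\geq-\eta
\end{equation*}
for every solution $u$ with data of size $1/\eta$, every admissible $\varphi$, and every $(\xi,q)\in\ah$ with $|\xi|\leq1/\eta$.
\end{proposition}
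\begin{proof}
The parameters $M,r,b,t,\ell$ are powers of $\eta$ that we fix at the end. No constant depends on this choice.

\textbf{Step 1:} Favorable media. Let $\mathcal Y$ be the set of all $y=(\varphi,G,H,\xi,q)$ such that $(\xi,q)\in\ah$, $|\xi|\leq1/\eta$, and $\varphi\geq0$, $G$, $H$ are Lipschitz functions supported in $\overline U$ with
\begin{equation*}
\|\varphi\|_{L^\infty}+\|G\|_{L^1}+\|H\|_{L^1}\leq B,\qquad\|(\varphi,G,H)\|_{W^{1,\infty}}\leq Br^{-d-1}.
\end{equation*}
By Lemma \ref{l.levels} we can fix $B=\eta^{-C}$ so that these bounds hold for every admissible $\varphi$ and the fields \eqref{eq:GH} in a regular medium. Note that $|q|\lesssim1$ by \eqref{eq:homgrowth}. Let $\mathcal Y_0\subset\mathcal Y$ be a maximal $r$-separated subset for the supremum norm. Discretizing on a grid of mesh comparable to $r^{d+2}/B$, we see that
\begin{equation*}
\log\#\mathcal Y_0\lesssim r^{-n},\qquad n=(d+1)^2.
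\end{equation*}

For each $y\in\mathcal Y_0$ we fix a corrector $e$ for $(\xi,q)$, with flux $\sigma$, and define
\begin{equation*}
Z_y(\w)=\int_U\varphi(x)\,(\sigma\cdot e)(\w,\tfrac x\e)-H(x)\cdot e(\w,\tfrac x\e)-\sigma(\w,\tfrac x\e)\cdot G(x)\dx.
\end{equation*}
By stationarity and Lemma \ref{l.corrector} (a), its expectation is
\begin{equation*}
\bar Z_y=q\cdot\xi\int\varphi-\xi\cdot\int H-q\cdot\int G.
\end{equation*}
We use this formula to define $\bar Z_y$ for all $y\in\mathcal Y$. By (A2) we have $Z_y\geq-Y$ with $Y=\int_U\varphi\Lambda+|H||e|+|\sigma||G|$. In view of (B1) and \eqref{eq:unweighted}, there is $\nu_1>1$, depending on $p$ and $\delta$, such that $\Lambda$, $e$ and $\sigma$ have norm $\lesssim1$ in $L^{\nu_1}(\Omega)$. Hence $\|Y\|_{L^{\nu_1}(\Omega)}\lesssim1$ by Minkowski's inequality. For the event $F=\{Z_y\leq\bar Z_y+\eta^2\}$ we obtain
\begin{equation*}
\eta^2=\E[\bar Z_y+\eta^2-Z_y]\leq\E\big[(\bar Z_y+\eta^2+Y)\mathbf 1_F\big]\lesssim\P(F)^{1-1/\nu_1}.
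\end{equation*}
So $\P(F)\geq4\pi_0$ for a number $\pi_0=\eta^C\leq\eta/2$. By Markov's inequality there is $K\lesssim1$ such that the energy of the corrector in $U$ exceeds $K$ with probability at most $\pi_0$. We will choose $\e$ so small that
\begin{equation}\label{eq:epschoice}
\P(\w\text{ is not }\ell\text{-regular})\leq\pi_0.
\end{equation}
Let $E_y$ be the set of $\ell$-regular $\w\in F$ for which the corrector is a gradient, satisfies Lemma \ref{l.corrector} (c), and has energy at most $K$ in $U$. Then $\P(E_y)\geq2\pi_0$.

\textbf{Step 2:} Typical media. Let $N=\lceil1/b\rceil$ and $h=b/(4N)$, so that $h\geq b^2/8$. We will have $\e\leq\ell\leq h$. For $k=0,\dots,N-1$ consider the grid of cubes
\begin{equation*}
Q_j^k=bj+4kh(1,\dots,1)+(0,b)^d,\qquad j\in\Z^d,
\end{equation*}
and keep those that meet $U$. Let $\Gamma_k$ be the open $2h$-neighborhood of the hyperplanes of the $k$-th grid. Every point lies in at most $d$ of the sets $\Gamma_k$.

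Let $X_j^k(\w)\in\R^\N$ be the list of generators of $\F(\e^{-1}(Q_j^k)_{h/2})$. For fixed $k$, the inner cubes $(Q_j^k)_{h/2}$ are at mutual distance at least $h\geq\e$. So $X^k=(X^k_j)_j$ has a product law by (B2). Since $\Omega$ is the completion of a standard Borel space, $E_y$ contains a Borel set of the same probability on which $X^k$ is a Borel map. Its image is analytic. Therefore $X^k(E_y)$ contains a compact set $\mathcal K_{y,k}$ of measure at least $\pi_0$.

We apply Theorem \ref{thm.Talagrand} to all the sets $\mathcal K_{y,k}$, with
\begin{equation*}
T^2=4\log(N\,\#\mathcal Y_0/\pi_0)+4/\eta,\qquad\text{so that}\quad T\lesssim r^{-n}\log(1/b).
\end{equation*}
Let $\Omega_0$ be the set of $\ell$-regular $\w$ such that $X^k(\w)$ has the property of Theorem \ref{thm.Talagrand} for all $k$ and all $y\in\mathcal Y_0$. Then $\P(\Omega_0)\geq1-\pi_0-e^{-1/\eta}\geq1-\eta$. This event does not depend on the data or on the solution.

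\textbf{Step 3:} Comparison. Let $\w\in\Omega_0$, and let $u$, $\varphi$, $(\xi,q)$ be as in the statement. With $G,H$ from \eqref{eq:GH}, the tuple $y=(\varphi,G,H,\xi,q)$ belongs to $\mathcal Y$. Choose $y_0\in\mathcal Y_0$ at distance at most $r$ from $y$. By Lemma \ref{l.levels} there is $k$ with
\begin{equation*}
\int_{\Gamma_k\cap D}(\En+1)\lesssim1/N\leq b.
\end{equation*}
Set $\mathsf c_j=\int_{Q_j^k}(\En+1)$ if $Q_j^k$ meets $\supp\varphi$, and $\mathsf c_j=0$ otherwise. Lemma \ref{l.nonconc}, applied with the radius $\sqrt d\,b$, gives $\max_j\mathsf c_j\lesssim b^\beta$. As $\sum_j\mathsf c_j\lesssim1$, we get $\sum_j\mathsf c_j^2\lesssim b^\beta$. By the definition of $\Omega_0$ there exist $\w'\in E_{y_0}$ and a set of indices $I$ such that
\begin{equation*}
\sum_{j\in I}\mathsf c_j\lesssim r^{-n}b^\beta,
\end{equation*}
and such that the coefficients of $\w$ and $\w'$ agree a.e.\ in $(Q_j^k)_{h/2}$ for all $j\notin I$. Define
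\begin{equation*}
\chi(x)=\sum_{j\notin I}\min\Big\{1,\Big(\tfrac2h\dist(x,\R^d\setminus Q_j^k)-1\Big)_+\Big\}.
\end{equation*}
This function has Lipschitz constant $L\leq16b^{-2}$, and the media agree on $\{\chi>0\}$. The set $S^\ell$ of Lemma \ref{l.comparison} is covered by $\Gamma_k\cap D$ and those cubes $Q_j^k$, $j\in I$, that meet $\supp\varphi$. Thus $\mu_S\lesssim r^{-n}b^\beta$.

We apply Lemma \ref{l.comparison} with $u_1=u$, $\w_1=\w$ and $\w_2=\w'$, and take for $\nabla u_2$ the corrector attached to $y_0$, realized in the medium $\w'$. The integral over $U$ in that lemma differs from $Z_{y_0}(\w')$ by an amount $\lesssim r$. Moreover $Z_{y_0}(\w')\leq\bar Z_{y_0}+\eta^2$ and $|\bar Z_{y_0}-\bar Z_y|\lesssim r$. Finally, $\int H=\int\varphi\sigma$, and $|\int G-\int\varphi\nabla u|\lesssim r+M^{-\beta}$ by Lemma \ref{l.levels}. Altogether,
\begin{equation*}
-\int\varphi\,(\sigma-q)\cdot(\nabla u-\xi)-\eta^2\lesssim M^{-\beta}+r+r^{-n}b^\beta+(Mb^{-2}+r^{-d})t^{-\beta}+b^{-2}t\ell^\beta.
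\end{equation*}

We now choose $1/M$ and $r$, then $b$, then $1/t$, and then $\ell$ as sufficiently high powers of $\eta$. In this order we can make the right-hand side, including its implicit factor $\eta^{-C}$, at most $\eta/2$. At the same time we can ensure $r\leq\eta/4$, $\sqrt d\,b\leq\eta^2/16$, $t\geq M$ and $\ell\leq\min\{r,h,b^{\gamma_0}\}$. Lastly, Lemma \ref{l.regular} provides $\gamma$ such that $\e\leq\eta^\gamma$ implies $\e\leq\ell$ and \eqref{eq:epschoice}.
\end{proof}

\begin{remark}\label{r.Zd}
For a $\Z^d$-stationary medium, we define $\ah$ through the $\R^d$-stationary medium obtained by a uniformly distributed shift \cite[p.~236]{JKO}. Undoing the shift gives $\Z^d$-stationary correctors, for which Lemma \ref{l.corrector} holds with expectations averaged over a unit cell. Lemma \ref{l.regular} is unchanged. The only other use of stationarity is in Step 1 above. Since $\varphi$, $G$ and $H$ are Lipschitz, the identity $\E[Z_y]=\bar Z_y$ and the bound on $Y$ hold there up to errors $\lesssim\e r^{-d-1}$, which are negligible for large $\gamma$.
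\end{remark}

\subsection{Proof of the quantitative theorems}
We need one more consequence of Lemma \ref{l.levels}.

\begin{lemma}\label{l.divcurl}
Let $\lambda\leq\eta/8$ and let $\w$ be $\lambda$-regular. Let $u$ be a solution with data of size $1/\eta$. Let $0\leq\psi\leq1$ be supported in $\overline{D_{\eta/2}}$ and Lipschitz with constant $2/\eta$. Then, for $z=u$ and for $z=u-g$,
\begin{equation*}
\Big|\int\psi\,\sigma\cdot\nabla z-\int\psi\,[\sigma]_\lambda\cdot[\nabla z]_\lambda\Big|\lesssim\lambda^\beta.
\end{equation*}
\end{lemma}
\begin{proof}
Let $v=P_M(u)$ or $v=P_M(u)-g$, respectively. By Lemmas \ref{l.levels} and \ref{l.weights} (ii), replacing $z$ by $v$ changes both integrals by an amount $\lesssim M^{-\beta}$. Testing with $\psi(v-[v]_{\lambda,\lambda})$ and using Lemma \ref{l.weights} (iii), we get
\begin{equation*}
\Big|\int\psi\,\sigma\cdot\nabla v-\int[\psi\sigma]_\lambda\cdot[\nabla v]_\lambda\Big|\lesssim M\lambda^\beta.
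\end{equation*}
Finally $|[\psi\sigma]_\lambda-\psi[\sigma]_\lambda|\lesssim\lambda[|\sigma|]_\lambda$, which contributes an error $\lesssim\lambda$ by Lemma \ref{l.weights} (ii). We conclude by taking for $1/M$ a small power of $\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main}]
We choose $\gamma_1$ so large that $\lambda\leq\eta^2/8$ and that every error below which is $\lesssim\lambda^\beta$ is at most $\eta/8$. We then apply Proposition \ref{p.core} with $\eta_1=\eta^{\gamma'}\leq\lambda$ in place of $\eta$, and set $\gamma_2=\gamma\gamma'$. The exponent $\gamma'$ is fixed below. On the resulting event the medium is $\lambda$-regular. The symbol $\lesssim$ continues to refer to $\eta$.

Let $x\in D_{\eta/2}$, and put $\xi_0=[\nabla u_\e]_\lambda(x)$ and $q_0=[\sigma_\e]_\lambda(x)$. Then $|\xi_0|+|q_0|\lesssim\lambda^{-d}$. Hence the pair $(\xi,q)$ from \eqref{eq:Minty} satisfies $|\xi|\lesssim\lambda^{-dp'}$. We fix $\gamma'$ so large that $|\xi|\leq1/\eta_1$ and that $\varphi=\rho_\lambda(x-\cdot)$ is admissible for $\eta_1$. Proposition \ref{p.core} then states that
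\begin{equation*}
(q_0-q)\cdot(\xi_0-\xi)\geq-\Delta(x)-\eta_1,\qquad\Delta:=[\sigma_\e\cdot\nabla u_\e]_\lambda-[\sigma_\e]_\lambda\cdot[\nabla u_\e]_\lambda.
\end{equation*}
So $\dhom(\xi_0,q_0)\leq2\Delta(x)+2\eta_1$ by \eqref{eq:Minty}. We integrate this inequality against a function $\psi$ as in Lemma \ref{l.divcurl} with $\psi=1$ on $D_\eta$. That lemma and the bound $|[\psi]_\lambda-\psi|\lesssim\lambda$ give $\int\psi\Delta\lesssim\lambda^\beta$, and \eqref{eq:main} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.rate}]
In this proof $C$ and $\beta$ may depend on all the data, but not on $\e$ or $\eta$. Let $\eta=\e^{1/\gamma_2}$ be small, and work on the event constructed in the previous proof. Write $u=u_\e$, $\sigma=\sigma_\e$ and $\bar\sigma=\ah(\nabla\bar u)$. Extend $z=u-g$, $\bar z=\bar u-g$ and $f$ by zero outside $D$. The energy of $u$ is at most $C$. By Lemma \ref{l.weights} (ii), $[\nabla z]_\lambda$ is bounded in $L^p(\R^d)$ and $[\sigma]_\lambda$ is bounded in $L^{p'}(D_\eta)$.

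Let $\psi$ be a cut-off function with $\psi=1$ on $D_{2\eta}$, $\psi=0$ outside $D_\eta$ and $|\nabla\psi|\leq1/\eta$. The layer $\Sigma=D\setminus D_{2\eta}$ has measure at most $C\eta$. By \eqref{eq:homgrowth} and the global Meyers estimate \cite[Chapter 6]{Gi}, we have $\nabla\bar u\in L^{p+\beta}(D)$. Poincar\'e's inequality near the Lipschitz boundary therefore gives
\begin{equation}\label{eq:layer}
\|[z]_\lambda\otimes\nabla\psi\|_{L^p}\leq C,\qquad\|\bar z\otimes\nabla\psi\|_{L^p}+\|\bar\sigma\|_{L^{p'}(\Sigma)}\leq C\eta^\beta.
\end{equation}

We have $-\Div([\sigma]_\lambda-\bar\sigma)=[f]_\lambda-f$ in $D_\eta$, and $[u]_\lambda-\bar u=[z]_\lambda-\bar z+O(\lambda)$. Also $|\int([f]_\lambda-f)\cdot v|\leq C\lambda\|\nabla v\|_{L^1}$ for $v\in W_0^{1,1}(D)$, and $\lambda\leq\eta^2$. Integrating by parts and using \eqref{eq:layer}, we find
\begin{equation*}
I:=\int\psi\,([\sigma]_\lambda-\bar\sigma)\cdot\nabla([u]_\lambda-\bar u)\leq C\eta^\beta-\int[\sigma]_\lambda\cdot([z]_\lambda\otimes\nabla\psi).
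\end{equation*}
For the last term we use the equation for $[\sigma]_\lambda$, then Lemma \ref{l.divcurl}, and then the equation for $\sigma$ tested with $z$:
\begin{align*}
-\int[\sigma]_\lambda\cdot([z]_\lambda\otimes\nabla\psi)&=\int\psi\big([\sigma]_\lambda\cdot\nabla[z]_\lambda-[f]_\lambda\cdot[z]_\lambda\big)\leq\int\psi\,(\sigma\cdot\nabla z-f\cdot z)+C\eta\\
&=\int_D(1-\psi)(f\cdot z-\sigma\cdot\nabla z)+C\eta\leq\int_\Sigma\big(|f||z|+\Lambda+|\sigma||\nabla g|\big)+C\eta.
\end{align*}
By \eqref{eq:unweighted} and Lemma \ref{l.weights} (i), we conclude that $I\leq C\eta^\beta$.

By \eqref{eq:main} there are measurable fields $\xi$ and $q=\ah(\xi)$ on $D_\eta$ with
\begin{equation*}
\int_{D_\eta}|\xi-[\nabla u]_\lambda|^p+|q-[\sigma]_\lambda|^{p'}\leq2\eta.
\end{equation*}
Hence $\int\psi\,(q-\bar\sigma)\cdot(\xi-\nabla\bar u)\leq C\eta^\beta$. On the other hand, \eqref{eq:hommono}, \eqref{eq:strong}, the energy bound for correctors and H\"older's inequality show that
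\begin{equation*}
|\xi-\xi'|^p\leq C\big((\ah(\xi)-\ah(\xi'))\cdot(\xi-\xi')\big)^{p/p_1}\big(1+|\xi|^p+|\xi'|^p\big)^{1-p/p_1}.
\end{equation*}
Another application of H\"older's inequality gives $\int\psi\,|\nabla([u]_\lambda-\bar u)|^p\leq C\eta^\beta$. By \eqref{eq:layer} and $|\Sigma|\leq C\eta$, the gradient of $\psi([u]_\lambda-\bar u)$ then has $L^1$-norm at most $C\eta^\beta$. Poincar\'e's inequality and the $W^{1,1}$-bound on $u$ yield $\|u-\bar u\|_{L^1(D)}\leq C\eta^\beta$. By \eqref{eq:unweighted} and regularity, $\nabla u$ is bounded in $L^s(D)$ for some $s>1$. Interpolation with the Sobolev inequality therefore gives $\|u-\bar u\|_{L^{d/(d-1)}(D)}\leq C\eta^\beta$.

It remains to treat all small $\e$ at once. For $\e\in[2^{-k},2^{1-k})$ put $\vartheta=2^{-k}/\e\in(\frac12,1]$. The function $\vartheta u_\e(\cdot/\vartheta)$ solves \eqref{eq:PDE} with the parameter $2^{-k}$ on $\vartheta D\subset U$, with data of at most twice the size. The constants above are uniform in $\vartheta$, so the event for $2^{-k}$ serves for all such $\e$. Let $\mathcal X=2^k$, where $k$ is the last index for which this event fails or for which $2^{-k/\gamma_2}$ is not yet small enough. Then $\P(\mathcal X>t)\leq Ct^{-1/\gamma_2}$.
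\end{proof}

\subsection{Optimality of the moment condition}
The following example uses thin, highly conducting fibers, in the spirit of \cite{FK}.

\begin{example}\label{ex.optimal}
Let $d\geq3$, $m=1$ and $p=2$. We show that there is $c_*>0$ with the following property. For all $\lambda\leq\eta\leq c_*$ and $\e\leq c_*\lambda$ there is a periodic linear medium with $c=\frac12$ and $\int_Uw\leq3$ for which the left-hand side of \eqref{eq:main} is at least $c_*$.

Let $n$ be a unit vector that is not parallel to an integer vector. The $\Z^d$-translates of the segment $[0,L]n$ are pairwise disjoint, and a segment has zero capacity since $d\geq3$. So there is a smooth function $\zeta$ that equals $1$ near the segment, is supported in its $1$-neighborhood, has translates with disjoint supports, and satisfies $\|\zeta\|_{L^2}+(L+1)\|\nabla\zeta\|_{L^2}\leq\frac1{10}$. Let $T\subset\{\zeta=1\}$ be a thin circular cylinder of length $L$ around the segment, and define
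\begin{equation*}
\mathbf a=1+|T|^{-1}\mathbf 1_{T+\Z^d},\qquad a(x,\xi)=\mathbf a(x)\xi,\qquad A=\mathbf a^{1/2}I,\qquad\Lambda=0.
\end{equation*}
Then $\int_U\mathbf a=2$ and $\int_Uw\leq3$. The periodic function $\phi(x)=-\sum_{k\in\Z^d}\zeta(x-k)\,\xi\cdot(x-k)$ satisfies $\xi+\nabla\phi=0$ on the cylinders. Using it in the cell problem shows that $I\leq\ah\leq\frac{101}{100}I$.

Now solve \eqref{eq:PDE} on $D=U$ with $f=0$ and $g=n\cdot x$ on $\overline U$, and write $u_\e=n\cdot x+z$. Then
\begin{equation*}
\int_U\mathbf a(\tfrac x\e)|\nabla z|^2=-|T|^{-1}\int_{U\cap\e(T+\Z^d)}n\cdot\nabla z.
\end{equation*}
A cylinder whose end faces do not meet $\overline U$ contributes nothing to the right-hand side, as one sees by integrating along lines parallel to $n$. There are at most $C\e^{-d}$ other cylinders, and each of them has volume at most $C\e^{d-1}|T|/L$ in $U$. The Cauchy-Schwarz inequality gives $\int_U\mathbf a(\frac x\e)|\nabla z|^2\leq C/(\e L)$. Hence both $\nabla z$ and $\mathbf a(\frac\cdot\e)\nabla z$ tend to zero in $L^1(U)$ as $L\to+\infty$. For large $L$, the pair $([\nabla u_\e]_\lambda,[\sigma_\e]_\lambda)$ is therefore within $C\e/\lambda$ of $(n,2n)$ on $U_\eta$. This point has a fixed positive distance from the graph of $\ah$, which proves the claim.
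\end{example}

\begin{thebibliography}{99}
\bibitem{Al} K.~S. Alexander, Approximation of subadditive functions and convergence rates in limiting-shape results, \emph{Ann. Probab.} 25 (1997).
\bibitem{AN} S. Andres and S. Neukamm, Berry-Esseen theorem and quantitative homogenization for the random conductance model with degenerate conductances, \emph{Stoch. Partial Differ. Equ. Anal. Comput.} 7 (2019).
\bibitem{AAKT} S. Armstrong, B. Avelin, T. Kuusi and A. Turpeinen, Coarse ellipticity and De Giorgi-Nash-Moser theory in the optimal range, arXiv:2610.11879.
\bibitem{AD} S. Armstrong and P. Dario, Elliptic regularity and quantitative homogenization on percolation clusters, \emph{Comm. Pure Appl. Math.} 71 (2018).
\bibitem{AK} S. Armstrong and T. Kuusi, Renormalization group and elliptic homogenization in high contrast, \emph{Invent. Math.} (2025).
\bibitem{AM} S. Armstrong and J.-C. Mourrat, Lipschitz regularity for elliptic equations with random coefficients, \emph{Arch. Ration. Mech. Anal.} 219 (2016).
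\bibitem{AS} S. Armstrong and C. Smart, Quantitative stochastic homogenization of convex integral functionals, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 49 (2016).
\bibitem{APS} D. Aruta, F. Prinari and F. Solombrino, Stochastic homogenization of nonconvex unbounded integral functionals with generalized Orlicz growth, arXiv:2603.29465.
\bibitem{BE} B. von Bahr and C.-G. Esseen, Inequalities for the $r$th absolute moment of a sum of random variables, $1\leq r\leq2$, \emph{Ann. Math. Statist.} 36 (1965).
\bibitem{BK} P. Bella and M. Kniely, Regularity of random elliptic operators with degenerate coefficients and applications to stochastic homogenization, \emph{Stoch. Partial Differ. Equ. Anal. Comput.} 12 (2024).
\bibitem{BS} P. Bella and M. Sch\"affner, Local boundedness and Harnack inequality for solutions of linear nonuniformly elliptic equations, \emph{Comm. Pure Appl. Math.} 74 (2021).
\bibitem{CDD} V. Chiad\`o Piat, G. Dal Maso and A. Defranceschi, $G$-convergence of monotone operators, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 7 (1990).
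\bibitem{CG} N. Clozeau and A. Gloria, Quantitative nonlinear homogenization: control of oscillations, \emph{Arch. Ration. Mech. Anal.} 247 (2023).
\bibitem{DMM} G. Dal Maso and L. Modica, Nonlinear stochastic homogenization and ergodic theory, \emph{J. Reine Angew. Math.} 368 (1986).
\bibitem{DS} R. De Arcangelis and F. Serra Cassano, On the homogenization of degenerate elliptic equations in divergence form, \emph{J. Math. Pures Appl.} 71 (1992).
\bibitem{EPPW} J. Engstr\"om, L.-E. Persson, A. Piatnitski and P. Wall, Homogenization of random degenerated nonlinear monotone operators, \emph{Glas. Mat.} 41 (2006).
\bibitem{FK} V.~N. Fenchenko and E.~Ya. Khruslov, Asymptotics of solutions of differential equations with strongly oscillating matrix of coefficients which does not satisfy the condition of uniform boundedness, \emph{Dokl. Akad. Nauk Ukrain. SSR Ser. A} (1981).
\bibitem{FN} J. Fischer and S. Neukamm, Optimal homogenization rates in stochastic homogenization of nonlinear uniformly elliptic equations and systems, \emph{Arch. Ration. Mech. Anal.} 242 (2021).
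\bibitem{Gi} E. Giusti, \emph{Direct Methods in the Calculus of Variations}, World Scientific, 2003.
\bibitem{GO} A. Gloria and F. Otto, An optimal variance estimate in stochastic homogenization of discrete elliptic equations, \emph{Ann. Probab.} 39 (2011).
\bibitem{GQ} A. Gloria and S. Qi, Moment bounds on correctors for the degenerate random conductance model, arXiv:2605.20115.
\bibitem{JKO} V.~V. Jikov, S.~M. Kozlov and O.~A. Oleinik, \emph{Homogenization of Differential Operators and Integral Functionals}, Springer, 1994.
\bibitem{KS} L. Koch and M. Sch\"affner, Regularity for monotone operators and applications to homogenization of $p$-Laplace type equations, arXiv:2504.18401.
\bibitem{NSS} S. Neukamm, M. Sch\"affner and A. Schl\"omerkemper, Stochastic homogenization of nonconvex discrete energies with degenerate growth, \emph{SIAM J. Math. Anal.} 49 (2017).
\bibitem{RR} M. Ruf and T. Ruf, Stochastic homogenization of degenerate integral functionals and their Euler-Lagrange equations, arXiv preprint, September 2021. (Statement numbers refer to this version.)
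\bibitem{RS} M. Ruf and M. Sch\"affner, New homogenization results for convex integral functionals and their Euler-Lagrange equations, arXiv:2303.15337.
\bibitem{Ta} M. Talagrand, Concentration of measure and isoperimetric inequalities in product spaces, \emph{Publ. Math. Inst. Hautes \'Etudes Sci.} 81 (1995).
\bibitem{Yu} V.~V. Yurinskii, Averaging of symmetric diffusion in a random medium, \emph{Sibirsk. Mat. Zh.} 27 (1986).
\bibitem{ZP} V.~V. Zhikov and S.~E. Pastukhova, Homogenization of degenerate elliptic equations, \emph{Sib. Math. J.} 49 (2008).
\end{thebibliography}

\end{document}
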